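\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\bT}{\mathbb{T}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Kr}{\mathcal{K}_{\rm ren}}
\newcommand{\Vr}{\mathcal{V}_{\rm ren}}
\newcommand{\Hr}{\mathcal{H}_{\rm ren}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
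\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sn}{\operatorname{sn}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\sfc}{\mathsf{c}}
\newcommand{\sfe}{\mathsf{e}}
\newcommand{\sfr}{\mathsf{r}}

\title{The Ehrenfest Time of the Gross-Pitaevskii Equation\\ and the Truncated Wigner Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ bosons on the three-dimensional torus in the Gross-Pitaevskii regime, for times that diverge with $N$. We determine when the Gross-Pitaevskii equation stops describing an unstable condensate, and what replaces it. If the linearized flow grows at the exponential rate $\lambda$, condensation and the Bogoliubov law for the fluctuations persist up to the Ehrenfest time $T_N \simeq (2\lambda)^{-1}\log N$. At this time Bose-Einstein condensation is lost. Up to any finite time beyond $T_N$, all reduced density matrices are given by the truncated Wigner approximation, an average over solutions of the Gross-Pitaevskii equation with random initial data. The results cover product states. For every repulsive potential we exhibit a stationary condensate that is destroyed in this way. If the linearized flow grows only polynomially, condensation persists up to times $N^c$.
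\end{abstract}

\section{Introduction}

We study a gas of $N$ bosons on the torus $\bT^3=(\bR/2\pi\mathbb{Z})^3$, with Hamilton operator
\begin{equation}\label{eq:HN}
H_N=\sum_{j=1}^N-\Delta_{x_j}+\sum_{i<j}V_N(x_i-x_j),\qquad V_N(x)=N^2V(Nx),
\end{equation}
on $L^2_s(\bT^{3N})$. The potential $V\geq0$ has compact support. Let $w$ be the solution of $2\Delta w+V(1-w)=0$ that vanishes at infinity. For large $|x|$ we have $w(x)=\mathfrak a/|x|$, where $\mathfrak a$ is the scattering length. We set $g=8\pi\mathfrak a$.

Let $\psi_{N,t}=e^{-iH_Nt}\psi_N$, and let $\gamma^{(k)}_{N,t}$ be its $k$-particle reduced density matrix, with trace one. If $\psi_N$ is a Bose-Einstein condensate in the orbital $\ph_0$, one expects that
\begin{equation}\label{eq:BEC}
\lim_{N\to\infty}\la\ph_t,\gamma^{(1)}_{N,t}\ph_t\ra=1 ,
\end{equation}
where $\ph_t$ solves the Gross-Pitaevskii equation
\begin{equation}\label{eq:GP}
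i\partial_t\ph_t=-\Delta\ph_t+g|\ph_t|^2\ph_t .
\end{equation}

For particles in $\bR^3$ and fixed $t$, \eqref{eq:BEC} was proved by Erd\H{o}s, Schlein and Yau \cite{ESY1,ESY2}. Other proofs were given in \cite{P,BDS,BK}, and the optimal rate was found in \cite{BS}. Caraci, Oldenburg and Schlein \cite{COS} went one order further. They approximated $\psi_{N,t}$ in norm by a Bogoliubov dynamics and deduced a central limit theorem; see \cite{CZW} for related moment bounds on compact time intervals. The errors in \cite{BS,COS} are negative powers of $N$ multiplied by $\exp(ce^{c|t|})$. Gr\"onwall arguments of this type reach at best times $c\log N$, with a constant that is not tied to the actual growth of the fluctuations. Longer times have been reached in the mean-field regime, when the condensate disperses \cite{DL,NRS} or is stationary and stable \cite{BBM}. These results do not say when the Gross-Pitaevskii equation fails, nor what happens afterwards.

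Physics suggests an answer. Quantum fluctuations perturb $\ph_0$ by a noise of size $N^{-1/2}$. If $\ph_t$ is unstable, with Lyapunov exponent $\lambda$, the noise becomes macroscopic at the time $(2\lambda)^{-1}\log N$ and depletes the condensate \cite{CD}. To compute beyond this time one adds half a quantum of Gaussian noise to each mode, solves \eqref{eq:GP} for each realization, and averages. This is the truncated Wigner approximation \cite{St,SLC}, a standard tool for cold atoms. Logarithmic Ehrenfest times are well understood in finite-dimensional semiclassical analysis \cite{BGP,DR}, and instabilities are known to limit the classical mean-field approximation to times of order $\log N$ \cite{HN}. We are not aware of a proof of the picture above for a continuum Bose gas.

In this paper we prove it for \eqref{eq:HN}. We locate the breakdown of \eqref{eq:BEC} up to a bounded error in time. We show that after the breakdown no orbital is completely occupied, and we derive the truncated Wigner approximation across the transition. We work on the torus because there \eqref{eq:GP} has unstable stationary solutions without any external field.

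The main difficulty is to follow the fluctuations from size one to size $\sqrt N$ with the exact growth rate. Classically one argues trajectory by trajectory, as in \cite{GS,G}, and stops when the perturbation becomes large. This is not available for a quantum state. Moreover, the singular interaction leaves us with control of only the first moment of the excitation energy. We construct a positive operator $\cQ_t$, which combines this energy with the squares of the low modes transported by the linearized flow. It obeys a Riccati inequality, which we integrate by passing to its resolvent. Once the fluctuations are macroscopic, we show that the de Finetti measure of the state is transported by \eqref{eq:GP} and lives on an unstable manifold. There it is determined by the Bogoliubov law at earlier times.

Some tools are borrowed. Renormalized annihilation operators like those in \eqref{eq:ren} were introduced in \cite{Br,BBCO} and used for dynamics in \cite{BK}. Correcting observables by the scattering solution goes back to \cite{P}. The description of macroscopic mixtures by transported measures follows \cite{AN,AL}.

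\section{Setting and Main Results}

Throughout, $V\in L^3(\bR^3)$ is non-negative, radial, compactly supported and not zero. We write $e_p$ for the normalized plane waves and $P_M$ for the projection onto the momenta $|p|\le M$. We fix a solution of \eqref{eq:GP} with
\begin{equation}\label{eq:smooth}
\|\ph_t\|_2=1,\qquad \sup_{t\geq0}\|\ph_t\|_{H^m}<\infty\quad\text{for all }m .
\end{equation}
We set $q_t=1-|\ph_t\ra\la\ph_t|$ and $h_t=-\Delta+g|\ph_t|^2$.

Linearizing \eqref{eq:GP} on the unit sphere, modulo phases, gives
\begin{equation}\label{eq:lin}
i\partial_tz_t=h_tz_t+g\,q_t\big(|\ph_t|^2z_t+\ph_t^2\,\overline{z_t}\big),\qquad z_t\perp\ph_t .
\end{equation}
Indeed, if $v_t$ solves the linearization of \eqref{eq:GP} and $\re\la\ph_t,v_t\ra=0$, then $q_tv_t$ solves \eqref{eq:lin}. In particular $q_t\dot\ph_t$ is a solution. We denote by $S(t;s):\{\ph_s\}^\perp\to\{\ph_t\}^\perp$ the real-linear flow of \eqref{eq:lin}. It preserves $\im\la\cdot,\cdot\ra$. Hence $\|S(s;t)\|=\|S(t;s)\|$, in the operator norm of $L^2$.

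We fix $\lambda,\nu\geq0$ such that
\begin{equation}\label{eq:upper}
\|S(t;s)\|\leq C\Lambda(t-s)\quad\text{for }0\le s\le t,\qquad \Lambda(t)=(1+t)^\nu e^{\lambda t}.
\end{equation}
Such numbers always exist, by \eqref{eq:smooth}. If $\lambda>0$, we define the \emph{Ehrenfest time} $T_N$ by $\Lambda(T_N)=\sqrt N$. Thus
\[
T_N=\frac{1}{2\lambda}\log N-\frac\nu\lambda\log\log N+O(1).
\]

To describe the initial data we write, as in \cite{LNSS}, $\psi_N=\sum_{n=0}^N\alpha_N^{(n)}\otimes_s\ph_0^{\otimes(N-n)}$ with $\alpha_N^{(n)}$ orthogonal to $\ph_0$ in each variable. We regard $U_N\psi_N=(\alpha_N^{(n)})_n$ as a vector in the Fock space over $\{\ph_0\}^\perp$, with number operator $\cN$. We assume that $\|\psi_N\|=1$ and that
\begin{equation}\label{eq:init}
\lim_{N\to\infty}\|U_N\psi_N-\Xi\|=0\qquad\text{for some }\Xi\text{ with }\la\Xi,\cN\Xi\ra<\infty .
\end{equation}
No assumption is made on the energy of $\psi_N$. The product state $\ph_0^{\otimes N}$ satisfies \eqref{eq:init}, with $\Xi$ the vacuum.

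For $z\perp\ph_t$, fluctuations are measured by the observable
\begin{equation}\label{eq:X}
X_t(z)=\frac1{\sqrt N}\sum_{j=1}^NO_{t,z}^{(j)},\qquad O_{t,z}=i|z\ra\la\ph_t|-i|\ph_t\ra\la z| .
\end{equation}
Its counterpart on Fock space is the field operator $\phi(z)=ia^*(z)-ia(z)$.

Our first theorem extends the Gross-Pitaevskii equation and the Bogoliubov law up to the Ehrenfest time.

\begin{theorem}\label{th:valid}
Assume \eqref{eq:smooth}, \eqref{eq:upper} and \eqref{eq:init}.
\begin{itemize}
\item[i)] Let $\lambda>0$ and $L>0$. There are $C>0$ and $\eps_N\to0$ such that, for all $0\le t\le T_N$,
\begin{equation}\label{eq:depl}
1-\la\ph_t,\gamma^{(1)}_{N,t}\ph_t\ra\leq C\,\frac{\Lambda(t)^2}{N}+\eps_N ,
\end{equation}
and, for all $z\perp\ph_t$ with $\|z\|_{H^4}\le L$,
\begin{equation}\label{eq:clt}
\Big|\la\psi_{N,t},e^{iX_t(z)/\Lambda(t)}\psi_{N,t}\ra-\la\Xi,e^{i\phi(S(0;t)z)/\Lambda(t)}\Xi\ra\Big|\le C\,\frac{\Lambda(t)}{\sqrt N}+\eps_N .
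\end{equation}
\item[ii)] Let $\lambda=0$. There is $c>0$, depending only on $\nu$, such that \eqref{eq:BEC} holds uniformly in $0\le t\le N^c$.
\end{itemize}
\end{theorem}

{\it Remark.} If $\Xi$ is quasi-free, \eqref{eq:clt} is a central limit theorem with the covariance of Bogoliubov theory, as in \cite{COS}. Here it holds whenever $T_N-t\to\infty$.

\medskip

The next theorem shows that $T_N$ is optimal whenever \eqref{eq:upper} is sharp.

\begin{theorem}\label{th:break}
Assume \eqref{eq:smooth}, \eqref{eq:upper} with $\lambda>0$, and \eqref{eq:init}. Suppose that, for some $c>0$,
\begin{equation}\label{eq:lower}
\|S(t;0)\|\geq c\Lambda(t)\qquad\text{for all }t\geq0 .
\end{equation}
Then, for every bounded sequence $s_N\in\bR$,
\[
\limsup_{N\to\infty}\big\|\gamma^{(1)}_{N,T_N+s_N}\big\|_{\rm op}<1 .
\]
\end{theorem}

{\it Remark.} Hence, for times $t_N\le T_N+O(1)$, complete condensation holds if and only if $T_N-t_N\to\infty$. Changing the effective equation does not help, because at $T_N$ the state is not completely condensed in any orbital.

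\medskip

To describe the state after the breakdown, let $\Xi$ be quasi-free. By this we mean that $\la\Xi,e^{i\phi(z)}\Xi\ra=e^{-Q(z)/2}$ for a real quadratic form $Q$. Choose cutoffs $\kappa_N\to\infty$ with $\kappa_N\le N^{1/15}$. Let $\xi_N$ be the centered Gaussian random vector in $\{\ph_0\}^\perp$ with
\begin{equation}\label{eq:noise}
\bE\,e^{2i\im\la z,\xi_N\ra}=\la\Xi,e^{i\phi(q_0P_{\kappa_N}z)}\Xi\ra\qquad\text{for all }z\perp\ph_0 .
\end{equation}
Its law is the Wigner measure of $\Xi$, truncated in momentum. For the product state, $\xi_N$ is obtained by applying $q_0P_{\kappa_N}q_0$ to white noise $\sum_p\zeta_pe_p$ with $\bE|\zeta_p|^2=1/2$. Let $u_{N,t}$ be the solution of \eqref{eq:GP} with the random initial datum
\[
u_{N,0}=\frac{\ph_0+N^{-1/2}\xi_N}{\|\ph_0+N^{-1/2}\xi_N\|_2}.
\]

\begin{theorem}\label{th:twa}
Assume \eqref{eq:smooth}, \eqref{eq:upper} with $\lambda>0$, and \eqref{eq:init} with $\Xi$ quasi-free. Then, for all $k\geq1$ and $s\in\bR$,
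\[
\lim_{N\to\infty}\ \sup_{0\le t\le T_N+s}\tr\Big|\gamma^{(k)}_{N,t}-\bE\,|u_{N,t}\ra\la u_{N,t}|^{\otimes k}\Big|=0 .
\]
\end{theorem}

{\it Remark.} Since $k$ is arbitrary, the theorem also describes single measurements. For a bounded observable $O$, the law of $N^{-1}\sum_jO^{(j)}$ is asymptotically that of $\la u_{N,t},Ou_{N,t}\ra$. At $T_N+s$ these solutions are not small perturbations of $\ph_t$, and the full nonlinear equation is needed.

{\it Remark.} The proof of Theorem \ref{th:twa} uses compactness and gives no rate. We do not treat times $(1+c)T_N$, hard cores or trapping potentials.

\medskip

The assumptions hold for all unstable stationary or periodic solutions, and such solutions always exist.

\begin{prop}\label{prop:ex}
\begin{itemize}
\item[i)] Let $\ph_t$ be a smooth normalized solution with $\ph_{t+\tau}=e^{-i\vartheta}\ph_t$ for some $\tau>0$ and $\vartheta\in\bR$. If $\|S(t;0)\|$ grows exponentially, then \eqref{eq:upper} and \eqref{eq:lower} hold for some $\lambda>0$ and some integer $\nu\geq0$.
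\item[ii)] For every $\mathfrak a>0$ there is a stationary solution $\ph_t(x)=e^{-i\mu t}A\sn(\omega x_1|m)$ to which i) applies. Here $\sn$ is the Jacobi elliptic function.
\end{itemize}
\end{prop}

{\it Remark.} The solution in ii) is a standing wave, or a pair of planar dark solitons. For every admissible $V$, the product state built on it remains condensed until $T_N$ and then fragments.

\section{Fluctuation energy}\label{sec:R}

We use second quantization on $L^2(\bT^3)$, and we often drop the index $t$. We set
\[
a_0=a(\ph_t),\qquad b_x=a_x-\ph_t(x)a_0,\qquad b(z)=a(q_tz),\qquad \cN=\int b_x^*b_x\,dx=N-a_0^*a_0 .
\]
Then $X_t(z)=N^{-1/2}(-ia_0^*b(z)+{\rm h.c.})$. We write $D_tA=\partial_tA+i[H_N,A]$ for the Heisenberg derivative. The conserved energy of $\ph_t$ is $\cE=\int(|\nabla\ph|^2+\frac g2|\ph|^4)$. All statements hold for $N$ large enough, with constants independent of $t$.

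Let $\chi$ be smooth and radial, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\geq1$. For $N^{-1/3}\le r\le1$ we set $w_r(x)=\chi(x/r)w(Nx)$. On the support of $V_N$, the function $f=1-w_r$ does not depend on $r$. The scattering equation gives
\begin{equation}\label{eq:scat}
2\Delta w_r+V_Nf=W_r,\qquad NW_r=r^{-3}W(\cdot/r),\qquad \int W=N\int V_Nf=g,
\end{equation}
with a fixed smooth, radial and compactly supported $W$. By Newton's theorem,
\begin{equation}\label{eq:wbd}
|w_r(x)|+|x||\nabla w_r(x)|\le \frac{C\,\mathbf 1(|x|\le r)}{N|x|} .
\end{equation}

The energy of the excitations is $\Hr=\Kr+\Vr$, where
\[
\Kr=\int\sfc_x^*\sfc_x\,dx,\qquad \Vr=\frac12\int V_N(x-y)\,\sfr_{xy}^*\sfr_{xy}\,dxdy,
\]
and
\begin{equation}\label{eq:ren}
\begin{split}
\sfc_x&=\nabla b_x+\sfe_x,\qquad \sfe_x=\int\nabla w_1(x-y)\ph(x)\ph(y)\,b_y^*\,a_0^2\,dy,\\
\sfr_{xy}&=a_xa_y-f(x-y)\ph(x)\ph(y)a_0^2 .
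\end{split}
\end{equation}

The observables also have to be renormalized. We fix $\ell=N^{-1/3}$ and write $\cM=\cN+N^{1/3}$. For a symmetric kernel $k$ let $B(k)=\int k(x,y)a_xa_y\,dxdy$. We define
\[
\cC(z)=a_0^{*2}B\big(w_\ell(x-y)\,m_z\big),\qquad m_z(x,y)=\tfrac12\big(\bar z(x)\bar\ph(y)+\bar\ph(x)\bar z(y)\big),
\]
and
\[
\wt X_t(z)=X_t(z)+\frac{i\,\cC(z)-i\,\cC(z)^*}{\sqrt N},\qquad \wt\cN=\cN+\cC(\ph)+\cC(\ph)^*,\qquad Y_t=\frac{\wt\cN}{\sqrt N} .
\]
These operators are bounded. They preserve the domain of $H_N$, because $w_\ell\in H^2$. With large constants $K_0,K_1$, the fluctuation energy is
\begin{equation}\label{eq:R}
\cR_t=H_N-N\cE-\sqrt N\,\wt X_t(q_t\dot\ph_t)+K_0\,\wt\cN+K_1N^{1/3}.
\end{equation}
Finally, let $E_M(t)$ be the family of the vectors $q_te_p$ and $iq_te_p$ with $|p|\le M$. The proofs of the next two statements are postponed to Section \ref{sec:proofR}.

\begin{prop}\label{prop:R}
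Assume \eqref{eq:smooth}. For suitable $K_0,K_1$ the following holds on $L^2_s(\bT^{3N})$.
\begin{itemize}
\item[a)] $\Hr+\cM\le\cR_t\le C(\Hr+\cM)$.
\item[b)] $\pm D_t\cR_t\le\eps\cR_t+C\eps^{-1}\cM$ for all $0<\eps\le1$.
\item[c)] Let $z_t$ solve \eqref{eq:lin}. Let $Z=\wt X_t(z_t)$ and $\sigma=\|z_t\|_{H^4}$, or let $Z=Y_t$ and $\sigma=1$. Then
\[
\pm D_tZ\le \frac{C\sigma}{\sqrt N}\,\cR_t,\qquad \pm i[\cR_t,Z]\le C\sigma\cR_t,\qquad Z^2\le C\sigma^2(\cN+1).
\]
Moreover $\pm(\wt X_t(z)-X_t(z))\le CN^{-1/2}\|z\|_{H^4}\cM$.
\item[d)] For $1\le M\le N^{1/40}$,
\[
\cN\le CM^{-2}\cR_t+C\Big(M^3Y_t^2+\sum_{e\in E_M(t)}\wt X_t(e)^2+1\Big).
\]
\item[e)] For $M\geq1$, $\ \sum_{|p|\le M}|p|^2\,b^*(e_p)b(e_p)\le C(\cR_t+M^2)$.
\end{itemize}
\end{prop}

\begin{lemma}\label{lm:init}
If $\psi_N$ satisfies \eqref{eq:init}, there are unit vectors $\psi_N'$ with $\|\psi_N-\psi'_N\|\to0$ and
\begin{equation}\label{eq:good}
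\la\psi'_N,\cN\psi'_N\ra\le C,\qquad \la\psi'_N,\cR_0\psi'_N\ra\le CN^{1/3}.
\end{equation}
\end{lemma}

The conclusions of our theorems are not affected by a change of $\psi_N$ that vanishes in norm. In Sections \ref{sec:growth}--\ref{sec:unst} we therefore assume that $\psi_N$ itself satisfies \eqref{eq:good}. We write $\la A\ra_t=\la\psi_{N,t},A\psi_{N,t}\ra$.

\section{Growth of fluctuations and proof of Theorem \ref{th:valid}}\label{sec:growth}

We use the bounds on $S(t;s)$ in Sobolev spaces from Lemma \ref{lm:S}. We also use that
\[
\Lambda(t+s)\le\Lambda(t)\Lambda(s),\qquad \Lambda(s)\le e^{-\lambda(t-s)}\Lambda(t)\quad\text{for }s\le t .
\]

\begin{prop}\label{prop:growth}
If $\lambda>0$, then
\begin{equation}\label{eq:growth}
\la\cR_t\ra_t\le C\big(\Lambda(t)^2+N^{1/3}e^{6\lambda t/5}\big)\qquad\text{for }0\le t\le T_N .
\end{equation}
If $\lambda=0$, there is $c>0$ such that $\la\cN\ra_t\le N^{1/2}$ for $0\le t\le N^c$.
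\end{prop}

\begin{proof}
{\it Step 1: a Lyapunov operator.} Let $\theta>0$ and $\eps=\min(\theta/2,1)$. We combine parts b) and d) of Prop.\ \ref{prop:R}, with $M=C/\eps$. With $K=C\eps^{-4}$ this gives
\begin{equation}\label{eq:DR}
D_t\cR_t\le\theta\cR_t+K\Big(Y_t^2+\sum_{e\in E_M(t)}\wt X_t(e)^2+N^{1/3}\Big).
\end{equation}
We fix a final time $T$ and a weight $\varpi_t=\varpi_0e^{-\theta t}$. For $t\le T$ we define
\[
\cQ_t=\varpi_t\cR_t+K\int_t^T\varpi_\tau\Big(Y_t^2+\sum_{e\in E_M(\tau)}\wt X_t\big(S(t;\tau)e\big)^2\Big)d\tau=:\varpi_t\cR_t+\mathbf Z^*\mathbf Z .
\]
Here $\mathbf Z$ is a column of self-adjoint operators, indexed by $\tau$ and $e$. Each entry is a multiple of an operator $Z$ as in Prop.\ \ref{prop:R} c). The total size of the column is $\Sigma_t$, where
\[
\Sigma_t^2=K\int_t^T\varpi_\tau\Big(1+\sum_{e\in E_M(\tau)}\|S(t;\tau)e\|_{H^4}^2\Big)d\tau .
\]
When we differentiate $\cQ_t$, the derivative of $\varpi_t$ and the boundary term of the integral cancel the right side of \eqref{eq:DR}, except for its last summand. Hence, for $\psi$ in the domain of $H_N$, Prop.\ \ref{prop:R} c) gives
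\begin{equation}\label{eq:DQ1}
\la\psi,D_t\cQ_t\,\psi\ra\le K\varpi_tN^{1/3}\|\psi\|^2+\frac{C\Sigma_t}{\sqrt N}\,\|\cR_t^{1/2}\mathbf Z\psi\|\,\|\cR_t^{1/2}\psi\| .
\end{equation}
To bound $\|\cR_t^{1/2}\mathbf Z\psi\|$ we expand the square of $\cQ_t$ and use the commutator bound in c):
\[
\|\cQ_t\psi\|^2\geq2\varpi_t\re\la\cR_t\psi,\mathbf Z^*\mathbf Z\psi\ra\geq2\varpi_t\|\cR_t^{1/2}\mathbf Z\psi\|^2-C\varpi_t\Sigma_t\|\cR_t^{1/2}\mathbf Z\psi\|\,\|\cR_t^{1/2}\psi\| .
\]
Since $\varpi_t\cR_t\le\cQ_t$, it follows that
\begin{equation}\label{eq:RZ}
\varpi_t\|\cR_t^{1/2}\mathbf Z\psi\|^2\le\|\cQ_t\psi\|^2+C\Sigma_t^2\la\psi,\cQ_t\psi\ra .
\end{equation}

{\it Step 2: the Riccati inequality.} Suppose that $\delta>0$ and $\beta_t\geq0$ satisfy
\begin{equation}\label{eq:cond}
\frac{\Sigma_t}{\varpi_t\sqrt N}\le\delta\beta_t,\qquad \delta\Sigma_t\le C,\qquad\int_0^T\beta_t\,dt\le C .
\end{equation}
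Then \eqref{eq:DQ1} and \eqref{eq:RZ} imply
\[
D_t\cQ_t\le K\varpi_tN^{1/3}+C\beta_t\,(\cQ_t+\delta^2\cQ_t^2).
\]
Let $G_t=\cQ_t(1+\delta^2\cQ_t)^{-1}$. By the resolvent identity,
\[
D_tG_t=(1+\delta^2\cQ_t)^{-1}(D_t\cQ_t)(1+\delta^2\cQ_t)^{-1}\le K\varpi_tN^{1/3}+C\beta_tG_t .
\]
This inequality is linear in $G_t$. By \eqref{eq:good} and c), $\la G_0\ra_0\le\la\cQ_0\ra_0\le C(\varpi_0N^{1/3}+\Sigma_0^2)$. The function $x/(1+\delta^2x)$ is operator monotone, $\cQ_t\geq\varpi_t\cN$ and $\cN\le N$. Therefore $\cN\le(\varpi_t^{-1}+\delta^2N)G_t$. With Gr\"onwall's lemma we find, for $t\le T$,
\begin{equation}\label{eq:Nbd}
\la\cN\ra_t\le C\big(\varpi_t^{-1}+\delta^2N\big)\big(\Sigma_0^2+(1+K/\theta)\,\varpi_0N^{1/3}\big).
\end{equation}

{\it Step 3: choice of the parameters.} Let $\lambda>0$ and $T\le T_N$. We take $\theta=6\lambda/5$, $\varpi_T=\Lambda(T)^{-2}$ and $\delta=\Lambda(T)/\sqrt N\le1$. Now $K$ and $M$ are constants. Since $\theta<2\lambda$,
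\[
\Sigma_t\le C\Lambda(T-t)/\Lambda(T)\le C .
\]
Thus \eqref{eq:cond} holds with $\beta_t=C\Lambda(T-t)e^{-\theta(T-t)}$, which is integrable because $\theta>\lambda$. At $t=T$, \eqref{eq:Nbd} reads
\[
\la\cN\ra_T\le C\big(\Lambda(T)^2+N^{1/3}e^{\theta T}\big).
\]
This holds for every $T\le T_N$. Inserting it in b), with $\eps\le\lambda$, we obtain \eqref{eq:growth}.

Let $\lambda=0$ and $T=N^c$. We take $\theta=1/T$ and $\varpi_0=1$. Then $M=CT$, and $K,\Sigma_t\le T^{n}$ for some $n$ depending only on $\nu$. For small $c$, \eqref{eq:cond} holds with $\beta_t=1/T$ and $\delta=CT^{n+1}/\sqrt N$. Then \eqref{eq:Nbd} gives $\la\cN\ra_t\le CT^{4n+3}N^{1/3}$.
\end{proof}

Next we show that the fluctuations follow the linearized flow.

\begin{prop}\label{prop:law}
Let $\lambda>0$ and $L>0$. There are $C>0$ and $\eps_N\to0$ with the following property. Let $0\le t\le T\le T_N$ and $z\perp\ph_T$ with $\|z\|_{H^4}\le L$. Set $z_\tau=S(\tau;T)z/\Lambda(T)$. Then
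\[
\Big|\la e^{iX_t(z_t)}\ra_t-\la\Xi,e^{i\phi(z_0)}\Xi\ra\Big|\le C\,\frac{\Lambda(T-t)\Lambda(t)^2}{\Lambda(T)\sqrt N}+\eps_N .
\]
\end{prop}

\begin{proof}
We have $\sigma_\tau:=\|z_\tau\|_{H^4}\le C\Lambda(T-\tau)/\Lambda(T)\le Ce^{-\lambda\tau}$. Let $Z=\wt X_\tau(z_\tau)$. By Prop.\ \ref{prop:R} c) and Gr\"onwall's lemma, $e^{-isZ}\cR_\tau e^{isZ}\le C\cR_\tau$ for $|s|\le1$. Hence
\[
\Big|\frac{d}{d\tau}\la e^{iZ}\ra_\tau\Big|=\Big|\int_0^1\la e^{isZ}(D_\tau Z)e^{i(1-s)Z}\ra_\tau\,ds\Big|\le\frac{C\sigma_\tau}{\sqrt N}\la\cR_\tau\ra_\tau .
\]
The unitaries $e^{isX_\tau(z_\tau)}$ likewise increase $\cN+1$ by at most a constant factor. By Duhamel's formula and the last bound in c), replacing $Z$ by $X_\tau(z_\tau)$ in $\la e^{iZ}\ra_\tau$ also costs at most $C\sigma_\tau N^{-1/2}\la\cR_\tau\ra_\tau$. We insert \eqref{eq:growth}, integrate over $\tau\in[0,t]$ and use $e^{\lambda T_N}\le\sqrt N$. This gives
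\[
\big|\la e^{iX_t(z_t)}\ra_t-\la e^{iX_0(z_0)}\ra_0\big|\le C\,\frac{\Lambda(T-t)\Lambda(t)^2}{\Lambda(T)\sqrt N}+CN^{-1/15}.
\]
Finally, $U_NX_0(z_0)U_N^*=-i(1-\cN/N)_+^{1/2}a(z_0)+{\rm h.c.}$ This differs from $\phi(z_0)$ by at most $CN^{-1/2}(\cN+1)$, as a form. Duhamel's formula and \eqref{eq:init} conclude the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:valid}]
The left side of \eqref{eq:depl} equals $\la\cN\ra_t/N$. So \eqref{eq:depl} and part ii) follow from Prop.\ \ref{prop:growth}, since $N^{1/3}e^{6\lambda T_N/5}\le N^{14/15}$. The bound \eqref{eq:clt} is Prop.\ \ref{prop:law} with $T=t$.
\end{proof}

\section{Limiting macroscopic evolution}\label{sec:macro}

Near $T_N$ the state is no longer a condensate, so we need a derivation of \eqref{eq:GP} for mixtures. We use three known results.

\begin{itemize}
\item[(F1)] For $u\in H^1(\bT^3)$, \eqref{eq:GP} has a global solution $\Phi_tu\in C(\bR;H^1)$, which conserves mass and energy. The map $\Phi_t$ is smooth on $H^1$, with derivatives bounded on bounded sets, locally uniformly in $t$ \cite{Bo}. There is no other weak solution in $L^\infty_{\rm loc}(\bR;H^1)$ with the same initial datum \cite{BGT,HS}.
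\item[(F2)] Bosonic density matrices $\gamma^{(k)}$ with $\tr_{k+1}\gamma^{(k+1)}=\gamma^{(k)}$ can be written as $\gamma^{(k)}=\int|u\ra\la u|^{\otimes k}d\mu(u)$. Here $\mu$ is a unique phase invariant probability measure on the unit sphere of $L^2$ \cite{HM}.
\item[(F3)] Let $\mu_s$ be a weakly continuous family of probability measures on $\bR^\infty$. Suppose that it solves the continuity equation, tested against smooth cylindrical functions, for a Borel vector field with integrable components. Then the $\mu_s$ are the marginals of a probability measure on integral curves of this field \cite[Theorem 7.1]{AT}.
\end{itemize}

\begin{prop}\label{prop:macro}
Let $\lambda>0$. Every sequence of values of $N$ has a subsequence along which
\[
\gamma^{(k)}_{N,T_N+s}\to\int|u\ra\la u|^{\otimes k}\,d\mu_s(u)
\]
in trace norm, for all $k$ and locally uniformly in $s\in\bR$. The $\mu_s$ are phase invariant probability measures on the unit vectors of $H^1$, and $\mu_s=(\Phi_s)_*\mu_0$.
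\end{prop}

\begin{proof}
{\it Step 1: compactness.} Let $\psi=\psi_{N,t}$ and $V_{ij}=V_N(x_i-x_j)$. By \eqref{eq:good}, $\la H_N\ra_t\le CN$. Hence
\begin{equation}\label{eq:apriori}
\|\nabla_j\psi\|\le C,\qquad\|V_{ij}^{1/2}\psi\|\le CN^{-1/2}.
\end{equation}
Let $O=|\alpha\ra\la\beta|$ act on the first $k$ particles, with trigonometric polynomials $\alpha,\beta$. Since $\int V_N\le C/N$, we have
\begin{equation}\label{eq:VO}
\|V_{ij}^{1/2}O\|+\|V_{ij}^{1/2}O^*\|\le CN^{-1/2}\qquad\text{for }i\le k .
\end{equation}
Therefore
\begin{equation}\label{eq:bbgky}
i\partial_t\la O\ra_t=\sum_{j\le k}\la[O,-\Delta_j]\ra_t+N\sum_{j\le k}\la[O,V_{j,k+1}]\ra_t+O(N^{-1}),
\end{equation}
and the right side is bounded. By \eqref{eq:apriori}, the $\gamma^{(k)}_{N,t}$ lie in a compact set of trace class operators. The Arzel\`a-Ascoli theorem and (F2) give a subsequence and the measures $\mu_s$.

{\it Step 2: $\|\nabla u\|_2^2\le\cE$ for $\mu_s$-almost every $u$.} By \eqref{eq:R}, $\cR_0\le C(H_N+N)$. By \eqref{eq:good} and Prop.\ \ref{prop:R} c), $\|(H_N-N\cE-\cR_0)\psi_N\|\le C\sqrt N$. It follows that
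\begin{equation}\label{eq:conc}
\|(H_N+N)^{-1/2}(H_N-N\cE)\psi\|\le CN^{1/6}
\end{equation}
at $t=0$, and hence at all times.

Let $J=-\Delta P_M$, and let $O=J^{\otimes k}$ act on the first $k$ particles. Let $H'$ be the Hamilton operator of the other $N-k$ particles, which commutes with $O$. By \eqref{eq:apriori} and \eqref{eq:VO}, $H_N-H'\geq0$ has bounded expectation in both $\psi$ and $O\psi$. Also $\la O\psi,H'O\psi\ra\le CN$. With \eqref{eq:conc} we get
\[
(N-k)\tr J^{\otimes(k+1)}\gamma_{N,t}^{(k+1)}\le\la O\psi,H'\psi\ra\le N\cE\,\tr J^{\otimes k}\gamma_{N,t}^{(k)}+CN^{2/3}.
\]
Thus $\int\la u,Ju\ra^kd\mu_s\le\cE^k$ for all $k$ and $M$, which proves the claim.

{\it Step 3: the interaction term.} In $N\la OV_{j,k+1}\ra_t$ we insert $P_R+(1-P_R)$, acting on particle $k+1$, to the left of $O$. By \eqref{eq:apriori} and \eqref{eq:VO}, the part with $1-P_R$ is $O(1/R)$. After relabeling, the part with $P_R$ is a finite sum of expectations of operators $|\alpha'\ra\la NV_{12}\beta'|$. Here $\alpha',\beta'$ are trigonometric polynomials in $k+1$ variables. We may assume that $\beta'$ is symmetric in $x_1,x_2$.

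Fix $r\in(0,1]$ and let $A=|\alpha'\ra\la Nw_r(x_1-x_2)\beta'|$. By \eqref{eq:wbd}, $\|A\|\le Cr^{1/2}$. By symmetry, $(\nabla_1-\nabla_2)\beta'=O(|x_1-x_2|)$. Hence \eqref{eq:scat} gives
\[
\Big(\sum_{i\le k+1}-\Delta_i+V_{12}\Big)Nw_r\beta'=N(V_N-W_r)(x_1-x_2)\,\beta'+O_{L^2}(r^{1/2}).
\]
Let $i\le k+1$ and $j>i$. Then $\|V_{ij}^{1/2}A\|\le CN^{-1/2}r^{1/2}$. The same bound holds for $\|V_{ij}^{1/2}A^*\|$ unless $(i,j)=(1,2)$. There are $O(N)$ such pairs. With \eqref{eq:apriori} we conclude that
\[
i\partial_t\la A\ra_t=\big\la\,|\alpha'\ra\la N(V_N-W_r)\beta'|\,\big\ra_t+O(r^{1/2}).
\]
After integration over a bounded time interval, we can therefore replace $NV_N$ by $NW_r$, with an error $O(r^{1/2})$. The function $NW_r$ is smooth and independent of $N$. The terms $V_{j,k+1}O$ are treated by taking adjoints.

We now let $N\to\infty$, then $r\to0$, and then $R\to\infty$. Step 2 justifies the last two limits. From \eqref{eq:bbgky} we obtain, in the sense of distributions,
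\[
\frac d{ds}\int F\,d\mu_s=\int F'(u)\big[i\Delta u-ig|u|^2u\big]\,d\mu_s(u)
\]
for $F(u)=\la u^{\otimes k},Ou^{\otimes k}\ra$. For monomials in the Fourier coefficients of $u$ and $\bar u$ that are not phase invariant, both sides vanish. By density, the identity holds for all smooth cylindrical $F$.

By (F3), the $\mu_s$ are marginals of a measure on weak solutions of \eqref{eq:GP}. By Step 2, these solutions are bounded in $H^1$. By (F1), $\mu_s=(\Phi_s)_*\mu_0$.
\end{proof}

\section{Unstable manifold and proof of Theorems \ref{th:break} and \ref{th:twa}}\label{sec:unst}

For a unit vector $u$ let $\pi_t(u)=\la u,\ph_t\ra\,q_tu$. This map is phase invariant, and
\[
\la u,O_{t,z}u\ra=2\im\la z,\pi_t(u)\ra .
\]
Where $\|q_tu\|_{H^1}$ is small, $\pi_t$ is a smooth chart for unit vectors modulo phases. In these charts, (F1) shows that the flow $\Phi_\tau$ with $0\le\tau\le1$ has the form
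\begin{equation}\label{eq:chart}
y\mapsto S(t+\tau;t)y+R_{t,\tau}(y),
\end{equation}
where $R_{t,\tau}(0)=0$ and, uniformly in $t$,
\[
\|R_{t,\tau}(y)-R_{t,\tau}(y')\|_{H^1}\le C\big(\|y\|_{H^1}+\|y'\|_{H^1}\big)\|y-y'\|_{H^1}.
\]

We fix a subsequence as in Prop.\ \ref{prop:macro}. By \eqref{eq:smooth}, we may also assume that $\ph_{T_N+s}\to\ph^\infty_s$ in every $H^m$, locally uniformly in $s\in\bR$. We denote by $q^\infty_s$, $\pi_s^\infty$ and $S^\infty$ the objects associated with the solution $\ph^\infty_s$. They are the limits of the shifted $q$, $\pi$ and $S$, and they satisfy the same bounds. We define the unstable manifold
\[
\cW=\Big\{u\in H^1:\ \|u\|_2=1,\ \ \sup_{n\in\mathbb N}e^{3\lambda n/5}\|q^\infty_{-n}\Phi_{-n}u\|_{H^1}<\infty\Big\}.
\]

\begin{lemma}\label{lm:W}
For $u\in\cW$, the limit $\mathsf y(u)=\lim_{n\to\infty}S^\infty(0;-n)\,\pi^\infty_{-n}(\Phi_{-n}u)$ exists in $H^1$. It determines $u$ up to a phase.
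\end{lemma}

\begin{proof}
Let $y_n=\pi^\infty_{-n}(\Phi_{-n}u)$. By \eqref{eq:chart}, $y_{n-1}=S^\infty(1-n;-n)y_n+R_n(y_n)$ for large $n$, and $\|R_n(y_n)\|_{H^1}\le Ce^{-6\lambda n/5}$. Since $\Lambda(n)e^{-6\lambda n/5}$ is summable, the limit exists. For large $n$,
\[
y_n=S^\infty(-n;0)\,\mathsf y(u)+\sum_{j>n}S^\infty(-n;1-j)R_j(y_j).
\]
Suppose that $\mathsf y(u)=\mathsf y(u')$, and let $d=\sup_{j\geq n_0}e^{3\lambda j/5}\|y_j-y_j'\|_{H^1}$. This number is finite. Subtracting the two identities gives $d\le Ce^{-3\lambda n_0/5}d$. Hence $d=0$ for large $n_0$, and $u=u'$ up to a phase.
\end{proof}

An injective Borel map between standard Borel spaces has a Borel inverse on its image. So a phase invariant probability measure on $\cW$ is determined by the law of $\mathsf y$. The next lemma computes this law for $\mu_0$. For smooth $z\perp\ph^\infty_0$ we set
\[
z_N^0=N^{-1/2}S(0;T_N)\,q_{T_N}z .
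\]
By Lemma \ref{lm:S}, this sequence is bounded in $H^4$.

\begin{lemma}\label{lm:mu}
We have $\mu_0(\cW)=1$ and, for all smooth $z\perp\ph_0^\infty$,
\begin{equation}\label{eq:char}
\int e^{2i\im\la z,\mathsf y(u)\ra}\,d\mu_0(u)=\lim_{N\to\infty}\la\Xi,e^{i\phi(z_N^0)}\Xi\ra .
\end{equation}
\end{lemma}

\begin{proof}
We divide the bound in Prop.\ \ref{prop:R} e) by $N$ and use \eqref{eq:growth}. Letting first $N\to\infty$ and then $M\to\infty$, we get
\[
\int\|q^\infty_{-n}u\|^2_{H^1}\,d\mu_{-n}(u)\le Ce^{-2\lambda n}.
\]
Since $\mu_{-n}=(\Phi_{-n})_*\mu_0$, the Borel-Cantelli lemma gives $\mu_0(\cW)=1$.

We apply Prop.\ \ref{prop:law} with $T=T_N$, $t=T_N-n$ and the vector $q_{T_N}z$. The operator $X_t(z_t)$ is then the empirical mean of a bounded one-particle observable, which converges in norm. By Prop.\ \ref{prop:macro}, its moments converge. Using the invariance of $\im\la\cdot,\cdot\ra$, we find
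\[
\la e^{iX_t(z_t)}\ra_t\to\int\exp\Big(2i\im\big\la z,S^\infty(0;-n)\pi_{-n}^\infty(\Phi_{-n}u)\big\ra\Big)d\mu_0(u).
\]
The error in Prop.\ \ref{prop:law} is at most $C\Lambda(n)e^{-2\lambda n}+\eps_N$. Letting $n\to\infty$ proves \eqref{eq:char}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:break}]
We pass to a subsequence that realizes the $\limsup$. By Lemma \ref{lm:S} c), there are $z_N\perp\ph_{T_N}$, bounded in every $H^m$, with $\|S(0;T_N)z_N\|_2\geq c\sqrt N$. Along a further subsequence the construction above applies, $s_N\to s$, and $z_N\to z$ in every $H^m$. We may also assume that $z_N^0$ converges in $L^2$. Its limit $z^0$ is not zero, because $z_N^0-N^{-1/2}S(0;T_N)z_N\to0$.

The field operator $\phi(z^0)$ has no eigenvectors, so $|\la\Xi,e^{i\phi(z^0)}\Xi\ra|<1$. By \eqref{eq:char}, $\mu_0$ is not concentrated on the multiples of a single vector. Neither is $\mu_s$, because $\Phi_s$ is invertible and commutes with phases. Hence the density matrix $\int|u\ra\la u|\,d\mu_s$ does not have rank one, and its norm is smaller than one.
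\end{proof}

\begin{proof}[Proof of Theorem \ref{th:twa}]
{\it Step 1: the random solution before $T_N$.} Let
\[
y_t=\pi_t(u_{N,t}),\qquad y^{\rm lin}_t=N^{-1/2}S(t;0)\xi_N,\qquad \rho_t=e^{-3\lambda(T_N-t)/5}.
\]
Since $Q(z)\le C\|z\|_2^2$, \eqref{eq:noise} gives $\bE\|\xi_N\|_{H^1}^2\le C\kappa_N^5\le CN^{1/3}$. For fixed $M$, it also gives $\bE\|P_MS(t;0)\xi_N\|_2^2\le C\Lambda(t)^2$. By Lemma \ref{lm:S} b),
\[
\bE\|y_t^{\rm lin}\|^2_{H^1}\le CN^{-1}\big(\Lambda(t)^2+N^{1/3}e^{\lambda t}\big)\le C\rho_t^2\big(e^{-4\lambda(T_N-t)/5}+e^{-\lambda t/5}\big).
\]
Consider the grid formed by $0$ and by the positive times $T_N-n$, $n\in\mathbb N$. Summing over the grid, we see that the event
\[
\|y_t^{\rm lin}\|_{H^1}\le K\rho_t\quad\text{at all grid points}
\]
has probability at least $1-CK^{-2}$.

We work on this event. We have $\|y_0-y_0^{\rm lin}\|_{H^1}\le\|y_0^{\rm lin}\|_{H^1}^3$. Moreover $\sum_{t'\le t}\Lambda(t-t')\rho_{t'}^2\le C\rho_t^2$, where the sum runs over the grid. Iterating \eqref{eq:chart}, we find by induction along the grid that
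\begin{equation}\label{eq:cl}
\|y_t-y_t^{\rm lin}\|_{H^1}\le CK^2\rho_t^2,\qquad\|q_tu_{N,t}\|_{H^1}\le CK\rho_t ,
\end{equation}
as long as $K\rho_t$ is smaller than a fixed constant. By \eqref{eq:chart}, the second bound extends to the times between grid points.

Let $\eps>0$. By \eqref{eq:depl} and \eqref{eq:cl}, there is $s_0$ with the following property. For large $N$ and all $t\le T_N-s_0$, both density matrices in the theorem are within $\eps$ of $|\ph_t\ra\la\ph_t|^{\otimes k}$ in trace norm. It remains to consider bounded $t-T_N$, and it is enough to do so along subsequences.

{\it Step 2: identification of the limit.} The energy of $u_{N,0}$ is bounded in probability. Hence the laws of the paths $s\mapsto u_{N,T_N+s}$, multiplied by a uniform random phase, are tight in $C(\bR;L^2)$. Each limit point is concentrated on weak solutions that are bounded in $H^1$. By (F1), it is the law of $s\mapsto\Phi_su$, with $u$ distributed according to a phase invariant measure $\mu'$. The second bound in \eqref{eq:cl} passes to the limit. Since $K$ is arbitrary, $\mu'(\cW)=1$.

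Let $z\perp\ph_0^\infty$ be smooth and $t=T_N-n$. By the first bound in \eqref{eq:cl},
\[
\im\la q_{T_N}z,S(T_N;t)y_t\ra=\im\la z_N^0,\xi_N\ra+O\big(K^2\Lambda(n)e^{-6\lambda n/5}\big).
\]
Since $z_N^0$ is bounded in $H^4$ and $\kappa_N\to\infty$, \eqref{eq:noise} gives
\[
\bE\,e^{2i\im\la z_N^0,\xi_N\ra}-\la\Xi,e^{i\phi(z_N^0)}\Xi\ra\to0 .
\]
We let $N$, $n$ and $K$ tend to infinity, in this order. We find that $\mu'$ satisfies \eqref{eq:char}. So $\mathsf y$ has the same law under $\mu'$ and $\mu_0$, and $\mu'=\mu_0$ by Lemma \ref{lm:W}. With Prop.\ \ref{prop:macro}, the two density matrices have the same limit, locally uniformly in $t-T_N$.
\end{proof}

\section{Fluctuation energy: proof of Prop.\ \ref{prop:R} and Lemma \ref{lm:init}}\label{sec:proofR}

Inside integrals, $V_N$, $f$, $w_r$ and $W_r$ are evaluated at $x-y$ unless stated otherwise, and $\ph\ph$ stands for $\ph(x)\ph(y)$. We write $A=O(\cN+1)$ if $|\la\psi,A\psi\ra|\le C\la\psi,(\cN+1)\psi\ra$. We write $A\approx A'$ if
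\[
|\la\psi,(A-A')\psi\ra|\le C\,\|\cM^{1/2}\psi\|\,\|(\Hr+\cM)^{1/2}\psi\| .
\]

We use the following standard facts. Each creation or annihilation operator has norm $O(\sqrt N)$ and changes $\cN$ by at most one. For a kernel $k$, with $k_x=k(x,\cdot)$,
\begin{equation}\label{eq:std}
\int b(k_x)b^*(k_x)\,dx\le\|k\|_{\rm op}^2\,\cN+\|k\|_2^2,\qquad a_0^{*2}\int k\,b_xb_y=N\|k\|_2\;O(\cN+1).
\end{equation}
Since $a_0^*a_0=N-\cN$, we have $N^{-1}a_0^{*2}a_0^2=N+O(\cN+1)$. Likewise $N^{-1}a_0^{*2}a_0b(z)=a_0^*b(z)+O(\cN+1)$ for bounded $\|z\|_2$.

We call a symmetric kernel \emph{short} if $|k|\le C\,\mathbf 1(|x-y|\le\ell)/(N|x-y|)$. Then $\|k\|_{\rm op}\le C\ell^2/N$ and $\|k\|_2\le C\ell^{1/2}/N$. Inserting $a_x=\ph(x)a_0+b_x$, we find that $B(k)$ differs from $\int k\,b_xb_y$ by an operator of norm $O(\ell^2)$. Hence
\begin{equation}\label{eq:short}
\|B(k)\psi\|+\|B(k)^*\psi\|\le C\ell^2\|\psi\|+C\ell^{1/2}N^{-1}\|(\cN+1)\psi\| .
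\end{equation}
If $A$ has norm $O(N)$ and changes $\cN$ by a bounded amount, then in the same way
\begin{equation}\label{eq:short2}
|\la\psi,AB(k)\psi\ra|\le C\la\psi,(N^{1/3}+\ell^{1/2}\cN)\psi\ra,\qquad\text{so that}\quad AB(k)\approx0 .
\end{equation}
The kernel of $\cC(z)$ is short. Since $N\ell^4=\ell$, \eqref{eq:short} gives
\begin{equation}\label{eq:diff}
\big(\wt X(z)-X(z)\big)^2\le C\|z\|_{H^4}^2\,\ell\,(\cN+1),\qquad N^{-1}(\wt\cN-\cN)^2\le C\ell\,(\cN+1).
\end{equation}

The following lemma is the step in which the scattering length enters the equations of motion. Let $\mathcal V_N$ be the interaction in \eqref{eq:HN}, and let
\[
F(z)=[a(z),\mathcal V_N]=\int\bar z(x)V_N\,a_y^*a_ya_x\,dxdy .
\]

\begin{lemma}\label{lm:pair}
For $\|z\|_{H^4}\le C$, not necessarily orthogonal to $\ph$,
\[
a_0^*F(z)-[\cC(z),H_N]\approx g\,a_0^*a(|\ph|^2z)+g\,a_0^*b(|\ph|^2z)+g\,b^*(\ph^2\bar z)a_0 .
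\]
\end{lemma}

\begin{proof}
{\it Step 1: the term $a_0^*F(z)$.} Writing $a_y^*=\bar\ph(y)a_0^*+b_y^*$, we have
\[
a_0^*F(z)=a_0^{*2}B(V_Nm_z)+a_0^*\int\bar z(x)V_N\,b_y^*\,a_xa_y .
\]
In the second summand we insert $a_xa_y=f\ph\ph\,a_0^2+\sfr_{xy}$. By Cauchy-Schwarz and $\int V_N\le C/N$, the part with $\sfr$ is bounded by $C\|\cN^{1/2}\psi\|\|\Vr^{1/2}\psi\|$. By \eqref{eq:scat}, the other part is $g\,b^*(\ph^2\bar z)a_0+O(\cN+1)$. Thus
\begin{equation}\label{eq:s1}
a_0^*F(z)\approx a_0^{*2}B(V_Nm_z)+g\,b^*(\ph^2\bar z)a_0 .
\end{equation}

{\it Step 2: the commutator.} Let $k=w_\ell m_z$. Then
\begin{equation}\label{eq:comm}
\begin{split}
[\cC(z),H_N]={}&a_0^{*2}B\big((-\Delta_x-\Delta_y+V_N)k\big)+[a_0^{*2},H_N]\,B(k)\\
&+2a_0^{*2}\int k(x,y)V_N(x-v)\,a_v^*a_y\,a_xa_v\,dxdydv .
\end{split}
\end{equation}
Since $m_z$ is symmetric and $C^2$, we have $(\nabla_x-\nabla_y)m_z=O(|x-y|)$. By \eqref{eq:scat} and \eqref{eq:wbd}, $(-\Delta_x-\Delta_y+V_N)k$ equals $(V_N-W_\ell)m_z$ plus a short kernel.

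For the second term in \eqref{eq:comm} we compute
\[
[a_0^{*2},H_N]=2a_0^*a^*(\Delta\ph)-2a_0^*\int\ph(x)V_N\,a_x^*a_y^*a_y-\int V_N\,\ph\ph\,a_x^*a_y^* .
\]
We insert $a_x^*a_y^*=f\bar\ph\bar\ph\,a_0^{*2}+\sfr_{xy}^*$. The terms without $\sfr$ are covered by \eqref{eq:short2}. The terms with $\sfr$ contribute at most
\[
C\sqrt N\,\|\Vr^{1/2}\psi\|\,\|B(k)\psi\|\le C\|\Vr^{1/2}\psi\|\,\|\cM^{1/2}\psi\| ,
\]
by \eqref{eq:short} and $\cN\le N$.

In the last term of \eqref{eq:comm} we insert $a_xa_v=f(x-v)\ph(x)\ph(v)a_0^2+\sfr_{xv}$. The first part is $a_0^{*2}\,d\Gamma(k')\,a_0^2$ with $\|k'\|_{\rm op}\le C\ell^2/N^2$. Its norm is at most $CN\ell^2=CN^{1/3}$. For the second part we use
\[
\|a^*(\bar k_x)\psi'\|\le C\ell^2N^{-1/2}\|\psi'\|+C\ell^{1/2}N^{-1}\|(\cN+1)^{1/2}\psi'\| .
\]
By Cauchy-Schwarz, this part is bounded by
\[
C\|\Vr^{1/2}\psi\|\Big(\int V_N(x-v)\|a^*(\bar k_x)a_va_0^2\psi\|^2dxdv\Big)^{1/2}\le C\|\Vr^{1/2}\psi\|\,\|\cM^{1/2}\psi\| .
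\]
We conclude that
\begin{equation}\label{eq:s2}
[\cC(z),H_N]\approx a_0^{*2}B(V_Nm_z)-a_0^{*2}B(W_\ell m_z).
\end{equation}

{\it Step 3: the soft potential.} Since $W$ is radial, $NW_\ell$ acts on $C^2$ functions as $g\delta$, up to an error $O(\ell^2)$. Inserting $a_x=\ph(x)a_0+b_x$, we get
\begin{equation}\label{eq:s3}
a_0^{*2}B(W_\ell m_z)\approx Ng\la z,|\ph|^2\ph\ra+2g\,a_0^*b(|\ph|^2z)+a_0^{*2}\int W_\ell m_z\,b_xb_y .
\end{equation}
The first two terms equal $g\,a_0^*a(|\ph|^2z)+g\,a_0^*b(|\ph|^2z)+O(\cN+1)$. In view of \eqref{eq:s1} and \eqref{eq:s2}, it remains to show that the last term is $\approx0$.

We write $W_\ell=W_1+\nabla\cdot\mathbf u$ with $\mathbf u=2\nabla(w_\ell-w_1)$. By \eqref{eq:wbd},
\[
\|\mathbf u\|_1\le \frac CN,\qquad \||x|\mathbf u\|_2\le \frac CN,\qquad\|\mathbf u\|_2^2+\int|\mathbf u||\nabla w_1|\le\frac{C}{N^2\ell}.
\]
The term with $W_1$ is $O(\cN+1)$, by \eqref{eq:std}. In the other term we integrate by parts in $x$. If the derivative hits $m_z$, the symmetrized kernel is $\frac12\mathbf u\cdot(\nabla_x-\nabla_y)m_z$, and the result is again $O(\cN+1)$.

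Otherwise we obtain $-a_0^{*2}\int m_z\,b_y\,\mathbf u\cdot(\sfc_x-\sfe_x)$. By Cauchy-Schwarz and \eqref{eq:std}, the part with $\sfc$ is bounded by $C\|\Kr^{1/2}\psi\|\,\|(\cN+\ell^{-1})^{1/2}\psi\|$. In the part with $\sfe$ we normal order $b_y$ and $b^*$. The normal ordered term is $O(\cN+1)$, since $N\mathbf u$ and $N\nabla w_1$ are bounded in $L^1$. The contraction is bounded by $CN^2\int|\mathbf u||\nabla w_1|+C\le C/\ell$. Since $\ell^{-1}=N^{1/3}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:R}]
{\it Part a).} Expanding the square in $\Vr$ gives
\[
\begin{split}
\mathcal V_N={}&\Vr+\frac12\,a_0^{*2}a_0^2\int V_Nf(1+w_1)|\ph\ph|^2\\
&+2\re a_0^{*2}a_0\,b\big((V_Nf*|\ph|^2)\ph\big)+\re a_0^{*2}\int V_Nf\,\bar\ph\bar\ph\,b_xb_y .
\end{split}
\]
Next we expand $\Kr$, integrate by parts in the cross term and symmetrize. The kinetic energy becomes
\[
\|\nabla\ph\|_2^2\,a_0^*a_0+2\re a_0^*b(-\Delta\ph)+\Kr-\int\sfe_x^*\sfe_x+\re a_0^{*2}\int\big(2\Delta w_1\,\bar\ph\bar\ph+k'\big)b_xb_y ,
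\]
with $|k'|\le C|x-y||\nabla w_1|$.

By \eqref{eq:scat}, the two terms with $b_xb_y$ add up to one with the kernel $W_1\bar\ph\bar\ph+k'$. Its $L^2$-norm is $O(1/N)$, so it is $O(\cN+1)$. Normal ordering and $\|\nabla w_1\|_1\le C/N$ give
\[
\int\sfe_x^*\sfe_x=a_0^{*2}a_0^2\int|\nabla w_1|^2|\ph\ph|^2+O(\cN+1).
\]
The even function $\frac12V_Nfw_1-|\nabla w_1|^2$ has integral $\frac12\int w_1W_1=O(N^{-2})$. Its second absolute moment is also $O(N^{-2})$. So it contributes $O(1)$. Using $N\int V_Nf=g$ in the remaining terms, we arrive at
\[
H_N=N\cE+2\re a_0^*b(h\ph)+\Hr+O(\cN+1).
\]
Here $2\re a_0^*b(h\ph)=\sqrt NX(q\dot\ph)$. By \eqref{eq:short2}, the operators $\cC$ in \eqref{eq:R} are bounded by $C(N^{1/3}+\ell^{1/2}\cN)$. Part a) follows by choosing first $K_0$ and then $K_1$ large.

{\it Part b) and the first bound in c).} Let $z=z_t$ be smooth in $t$, with $\|z\|_{H^4}+\|\dot z\|_\infty\le C$. Using \eqref{eq:GP}, we compute
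\begin{equation}\label{eq:DT}
iD_t\big(a_0^*a(z)\big)=\big(g\,a^*(|\ph|^2\ph)-F(\ph)^*\big)a(z)+a_0^*a(-\Delta z-i\dot z)+a_0^*F(z).
\end{equation}
Moreover $iD_t\,\cC(z)\approx[\cC(z),H_N]$, since $\partial_t\,\cC(z)\approx0$ by \eqref{eq:short2}.

Suppose first that $z$ solves \eqref{eq:lin}, so that $a(z)=b(z)$. In $F(\ph)^*b(z)$ we insert $a_x^*a_y^*=f\bar\ph\bar\ph\,a_0^{*2}+\sfr_{xy}^*$. The part with $\sfr$ is bounded by $C\|\Vr^{1/2}\psi\|\|\cN^{1/2}\psi\|$. The other part is $g\|\ph\|_4^4\,a_0^*b(z)+O(\cN+1)$, and so is $g\,a^*(|\ph|^2\ph)b(z)$. Hence the first term in \eqref{eq:DT} is $\approx0$. Since $hz-i\dot z\perp\ph$, Lemma \ref{lm:pair} gives
\[
iD_t\big(a_0^*b(z)-\cC(z)\big)\approx a_0^*b\big(hz+g|\ph|^2z-i\dot z\big)+g\,b^*(\ph^2\bar z)a_0 .
\]
Adding the adjoint and using \eqref{eq:lin}, we find
\[
\sqrt N\,D_t\wt X(z)\approx-2\re a_0^*b\big(hz+g|\ph|^2z+g\ph^2\bar z-i\dot z\big)=0 .
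\]

For $z=\ph$, the right side of \eqref{eq:DT} is $A-A^*$, with $A=a_0^*F(\ph)-g\,a_0^*a(|\ph|^2\ph)$. By Lemma \ref{lm:pair}, $A-[\cC(\ph),H_N]$ is $\approx$ to a self-adjoint operator. Hence $D_t\wt\cN\approx0$.

Since $q_t\dot\ph_t$ solves \eqref{eq:lin}, we get $D_t\cR_t\approx0$, which implies b). The bound on $D_tZ$ in c) follows from a) and from the real-linearity of $\wt X(z)$ in $z$.

{\it The other bounds in c).} The bounds on $Z^2$ and on $\wt X-X$ follow from \eqref{eq:diff} and \eqref{eq:short2}. For the commutator we may assume that $\sigma\le1$. Up to the operators $\cC$ and $\cC^*$, we have $\sqrt NZ=d\Gamma(O)$, where $O=O_{t,z}$ or $O=q_t$. In the same sense, $\cR_t=H_N-d\Gamma(O')+{\rm const}$, where $O'=O_{t,q\dot\ph}-K_0q_t$.

Each $\cC$ is a sum over pairs of two-particle operators of norm $O(\ell^{1/2}/N)$. Its commutators with $d\Gamma(O)$, $d\Gamma(O')$ and the other $\cC$, $\cC^*$ therefore have norm $O(N\ell^{1/2})=O(N^{5/6})$. Since $i[H_N,Z]=D_tZ-\partial_tZ$, we obtain
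\[
\sqrt N\,i[\cR_t,Z]\approx d\Gamma(A)+A',\qquad A=-\partial_tO-i[O',O],\qquad\|A'\|\le CN^{5/6}.
\]
In both cases $\la\ph,A\ph\ra=0$. For $O=q_t$ this is clear. For $O=O_{t,z}$, the two terms contribute $-2\im\la\dot\ph,z\ra$ and $2\im\la q\dot\ph,z\ra$. Hence $d\Gamma(A)=\sqrt N\,O(\cN+1)$. Dividing by $\sqrt N$ gives $\pm i[\cR_t,Z]\le C\cR_t$.

{\it Parts d) and e).} The kernel of $\sfe_x$ is $\nabla_x(w_1\ph\ph)-w_1\nabla\ph(x)\ph(y)$. It has operator norm $O(1/N)$, and norm $O(1/N)$ in $H^{-1}_xL^2_y$. We write $\nabla b_x=\sfc_x-\sfe_x$, pass to Fourier space and use \eqref{eq:std}. This gives
\begin{equation}\label{eq:minp}
\sum_p\min(|p|^2,M^2)\,b^*(e_p)b(e_p)\le C(\Kr+\cN+M^2),
\end{equation}
which proves e).

For $z=qe_p$ let $A=a_0^*b(z)$. Then $A^*A=b^*(z)(N-\cN)b(z)$, and $A^*A\le\frac N2(X(z)^2+X(iz)^2)$. Hence
\[
b^*(e_p)b(e_p)\le X(z)^2+X(iz)^2+\cN^2/N .
\]
We use this for $|p|\le M$ and \eqref{eq:minp} for $|p|>M$. By \eqref{eq:diff}, passing to $\wt X$ and $Y$ costs $CM^{11}\ell(\cN+1)$. This error can be absorbed, because $M^{11}\ell\to0$. This proves d).
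\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:init}]
Suppose first that $\Xi$ has finitely many components, all smooth, and let $\psi^0=U_N^*\Xi$. Let $k=(q\otimes q)(w_\ell\ph\ph)$. It differs from $w_\ell\ph\ph$ by $O(\ell^2/N)$ in $C^1$. We set
\[
A=\frac12\int k(x,y)\,b_x^*b_y^*\,a_0^2,\qquad\psi'=e^{-A}\psi^0 .
\]
If $\psi$ has at most $n_0$ excitations, then $\|A^n\psi\|\le(C\ell^{1/2})^n\prod_{j=1}^n(n_0+2j)\|\psi\|$. Hence
\begin{equation}\label{eq:eA}
\|(\cN+1)(e^{-A}-1)\psi\|\le C_{n_0}\ell^{1/2}\|\psi\| .
\end{equation}
The operator $e^{-A}$ commutes with $a_0$ and $b_x^*$. Moreover $b_xe^{-A}=e^{-A}(b_x-b^*(k_x)a_0^2)$. Therefore
\[
\sfc_x\psi'=e^{-A}\big(\nabla b_x+b^*(k'_x)a_0^2\big)\psi^0,\qquad k'=\nabla w_1\,\ph\ph-\nabla_xk .
\]
Since $\|k'\|_2^2\le C/(N^2\ell)$, \eqref{eq:eA} gives
\[
\limsup_{N\to\infty}\ \ell\,\la\psi',\Kr\psi'\ra\le C\la\Xi,(\cN+1)\Xi\ra ,
\]
with $C$ independent of $\Xi$.

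On the support of $V_N$ we have
\[
\sfr_{xy}=(\ph(x)b_y+\ph(y)b_x)a_0+b_xb_y+w_\ell\ph\ph\,a_0^2 .
\]
We move $e^{-A}$ to the left and normal order. The contraction $-k(x,y)a_0^2$ cancels the last summand, up to $O(\ell^2)$. Hence $\|\sfr_{xy}\psi'\|\le C_\Xi\sqrt N$, and $\la\psi',\Vr\psi'\ra\le C_\Xi$.

By \eqref{eq:eA} and Prop.\ \ref{prop:R} a), the normalized $\psi'$ satisfies \eqref{eq:good} for large $N$. The constant depends only on $\la\Xi,\cN\Xi\ra$. A general $\Xi$ is the limit of vectors of the above type with bounded expectation of $\cN$. A diagonal argument concludes the proof.
\end{proof}

\appendix

\section{Properties of $S(t;s)$ and proof of Prop.\ \ref{prop:ex}}

\begin{lemma}\label{lm:S}
Assume \eqref{eq:smooth} and \eqref{eq:upper}.
\begin{itemize}
\item[a)] For $m\in\mathbb N$ and $t,s\geq0$, the norm of $S(t;s)$ on $H^m$ is at most $C\Lambda(|t-s|)$ if $\lambda>0$. It is at most $C(1+|t-s|)^{\nu+m}$ if $\lambda=0$.
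\item[b)] Let $\lambda>0$ and $m\in\{0,1\}$. There is $M$ such that all solutions of \eqref{eq:lin} satisfy
\[
\|z_t\|_{H^m}\le Ce^{\lambda t/2}\|z_0\|_{H^m}+C\int_0^te^{\lambda(t-\tau)/2}\|P_Mz_\tau\|_2\,d\tau .
\]
\item[c)] Let $\lambda>0$ and assume \eqref{eq:lower}. For large $t$ there is $z\perp\ph_t$ with $\|S(0;t)z\|_2\geq c\Lambda(t)$. Each Sobolev norm of $z$ is bounded uniformly in $t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L_ty=-\Delta y+2g|\ph_t|^2y+g\ph_t^2\bar y$. This operator is symmetric for $\re\la\cdot,\cdot\ra$. For $m\geq0$, the function $y=(1-\Delta)^{(m-1)/2}z$ solves $i\dot y=L_ty+r$ with $\|r\|_{H^1}\le C\|z\|_{H^{m-1}}$. For large $C_0$, the quantity $E=\re\la y,(L_t+C_0)y\ra$ is comparable to $\|z\|_{H^m}^2$. Since $\re\la L_ty,iL_ty\ra=0$, we have
\begin{equation}\label{eq:LY}
\Big|\frac d{dt}E^{1/2}\Big|\le C\|z_t\|_{H^{m-1}} .
\end{equation}
Part a) follows by induction on $m$. For $m\le1$ we have $\|z\|_{H^{m-1}}\le M^{-1}\|z\|_{H^m}+\|P_Mz\|_2$. With $M$ large, Gr\"onwall's lemma gives b).

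For c), choose a unit vector $z_0$ with $\|z_t\|_2\geq c\Lambda(t)$, and apply b) with $m=0$. The times $\tau\le t-t_0$ contribute at most $Ce^{-\lambda t_0/2}\Lambda(t)$. So, for a large fixed $t_0$, there are $\tau\in[t-t_0,t]$ and $e\in E_M(\tau)$ with
\[
|\im\la S(0;\tau)e,z_0\ra|=|\im\la e,z_\tau\ra|\geq c'\Lambda(t).
\]
We take $z=S(t;\tau)e$.
\end{proof}

\begin{proof}[Proof of Prop.\ \ref{prop:ex}]
i) Let $\mathsf M=e^{i\vartheta}S(\tau;0)$, so that $S(n\tau;0)=e^{-in\vartheta}\mathsf M^n$. The bound \eqref{eq:LY} does not use \eqref{eq:upper}. With $m=0$ it gives
\[
\|\mathsf M^nz\|_2\le C\|z\|_2+C_n\|z\|_{H^{-1}},
\]
where $C$ does not depend on $n$. The embedding $L^2\subset H^{-1}$ is compact. By Nussbaum's formula \cite{Nu}, the essential spectral radius of the complexification of $\mathsf M$ is at most one.

By assumption, the spectral radius is $e^{\lambda\tau}$ for some $\lambda>0$. The spectrum on the circle of this radius thus consists of finitely many isolated eigenvalues of finite multiplicity. Let $\nu+1$ be the size of their largest Jordan block. Then $\|\mathsf M^n\|$ is comparable to $n^\nu e^{\lambda\tau n}$. By periodicity, \eqref{eq:upper} and \eqref{eq:lower} follow.

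ii) For $m\in(0,1)$ let $\omega=2\mathsf K(m)/\pi$, where $\mathsf K$ is the complete elliptic integral of the first kind. Then $1<\omega^2<(1-m)^{-1}$, and $\sn(\omega x_1|m)$ has period $2\pi$. With $gA^2=2m\omega^2$ and $\mu=(1+m)\omega^2$, the function $\ph=A\sn(\omega x_1|m)$ solves $-\Delta\ph+g\ph^3=\mu\ph$. The quantity $g\|\ph\|_2^2$ is continuous in $m$, and it runs from $0$ to $\infty$. So we can choose $m$ with $\|\ph\|_2=1$.

For $z_t=e^{-i\mu t}(\alpha_t(x_1)+i\beta_t(x_1))\cos x_2$, with real $\alpha_t,\beta_t$, equation \eqref{eq:lin} reads
\[
\dot\alpha=L_-\beta,\qquad\dot\beta=-L_+\alpha,\qquad L_-=-\partial_1^2+g\ph^2-\mu+1,\qquad L_+=L_-+2g\ph^2 .
\]
A direct computation gives $L_-\dn=(1-\omega^2)\dn$, so $L_-$ has a negative eigenvalue. Let $c=1+m-\sqrt{1-m+m^2}$, which lies in $[m,1)$. Then $1-c\sn^2$ is a positive eigenfunction of $L_+$, with eigenvalue
\[
1-\omega^2(1+m-2c)\geq1-\omega^2(1-m)>0 .
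\]
Hence $L_+>0$. The infimum of $\la\beta,L_-\beta\ra/\la\beta,L_+^{-1}\beta\ra$ is therefore a negative number $-\lambda_0^2$. It is attained, since the operators have compact resolvent. If $\beta$ is a minimizer and $\alpha=-\lambda_0L_+^{-1}\beta$, then $e^{\lambda_0t}(\alpha,\beta)$ is a growing solution. This is the transverse instability of dark solitons; compare \cite{RT}.
\end{proof}

\end{document}
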